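\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\title{Orders of vanishing of level one Hecke eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cuspidal Hecke eigenform for $\SL_2(\Z)$, of any weight, vanishes to order at most $2$ at every point of the upper half-plane. This bound is attained. At the two elliptic points the order is always the least one that the weight allows.
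\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a cuspidal Hecke eigenform of weight $k$ for $\SL_2(\Z)$, and write $\ord_\tau f$ for its order of vanishing at a point $\tau$ of the upper half-plane $\HH$. By the valence formula, $f$ has about $k/12$ zeros modulo $\SL_2(\Z)$. The Hecke relations show that its zero at the cusp is simple.

One expects the zeros in $\HH$ to resemble those of a random modular form; Ghosh and Sarnak \cite{GS} use such a model to predict how many of them are real. In particular, many zeros should never collide. Rudnick \cite{Rud} deduced from quantum unique ergodicity, later proved by Holowinsky and Soundararajan \cite{HS}, that the zeros become equidistributed as $k\to\infty$. This gives $\ord_\tau f=o(k)$.

We ask whether there is a bound independent of the weight, that is, whether
\begin{equation}
M:=\sup_{k}\ \sup_{f}\ \sup_{\tau\in\HH}\ \ord_\tau f
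\end{equation}
is finite. With $\rho=e^{2\pi i/3}$, the transformation law forces $\ord_\rho f\equiv k \pmod 3$ and $\ord_i f\equiv k/2\pmod 2$, so $M\ge 2$. Our main result says that $M=2$.

\begin{theorem}[Theorem \ref{Main}]\label{MainIntro}
Let $f$ be a cuspidal Hecke eigenform for $\SL_2(\Z)$. Then
\[
\ord_\tau f\le 2\quad\text{for all }\tau\in\HH,\qquad\text{and}\qquad \ord_i f\le 1 .
\]
In particular, $f(i)\neq0$ if $4\mid k$, and $f(\rho)\ne0$ if $6\mid k$.
\end{theorem}

The best earlier bounds that we know come from the effective equidistribution theorems of Lester, Matom\"aki and Radziwi\l\l\ \cite[Theorems 1.1 and 1.2]{LMR}. At a fixed point these save a small power of $\log k$ over the trivial bound $O(k)$, and they save a power of $k$ under the generalized Lindel\"of hypothesis. For Eisenstein series the analogue of Theorem \ref{MainIntro} follows from the work of Rankin and Swinnerton-Dyer \cite{RSD}, who account for all the zeros by sign changes along an arc. That method does not apply when the zeros spread over the whole fundamental domain.

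The theorem can be restated in terms of the polynomial in $j$ which cuts out the zeros.

\begin{corollary}\label{Faber}
Write $k=12d+4a+6b$ with $a\in\{0,1,2\}$ and $b\in\{0,1\}$, and write $f=\Delta^dE_4^aE_6^b\,\Psi(j)$, where $\Psi$ is a polynomial of degree $d-1$. Then $\Psi$ is cube-free and $\Psi(0)\Psi(1728)\neq0$.
\end{corollary}

Presumably $\Psi$ is squarefree. We do not prove this: our argument does not exclude a double zero at a non-elliptic point. For the derivative of $f$ we do obtain simplicity.

\begin{corollary}\label{Critical}
If $f$ is a cuspidal Hecke eigenform for $\SL_2(\Z)$, then every zero of $f'$ in $\HH$ is simple.
\end{corollary}

This extends to cusp forms a theorem of Gun and Oesterl\'e \cite{GO} on Eisenstein series. We follow them in using Chudnovsky's algebraic independence theorem to study critical points.

The idea of the proof is to show that $f,f',f''$ cannot vanish simultaneously modulo a prime above $2$, once they are written in a suitable coordinate and rescaled. On the Legendre $\lambda$-line, the correspondence $T_3$ moves each $2$-adically integral point by a multiple of $4$. Taylor's formula therefore turns the equation $T_3f=a_3f$ into a linear differential equation. Its order grows with $k$, but modulo $2$ it has order three, and this excludes triple zeros away from the cusps. Near the cusps we use $T_2$ to compare $f$ with the odd part of its Fourier series.

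The modular equation of degree three was used by Nicolas and Serre \cite{NS} to study $T_3$ modulo $2$, and the congruence for $a_3$ that we need is of the kind found by Hatada \cite{Hat}. The $p$-adic analytic behaviour of Hecke operators away from $p$ has been studied by Goren and Kassaei \cite{GK} and by Pan \cite{Pan}. Our proof of Theorem \ref{MainIntro} uses only classical identities for $\theta$ and $\lambda$.

\section{Main Estimates and Proofs}

\subsection{Setup and notation}

Put $q=e^{\pi i\tau}$ and $\theta=\sum_{n\in\Z}q^{n^2}$, and let $\lambda=16q-128q^2+\cdots$ be the Legendre modular function. Then $\lambda:\HH\to\C\setminus\{0,1\}$ is a covering map, and $\theta$ has no zeros in $\HH$. We write
\[
A=\lambda(1-\lambda),\qquad A'=1-2\lambda .
\]
We will use the classical formulas
\begin{equation}\label{jformulas}
j(\tau)=\frac{256(1-A)^3}{A^2},\qquad
j(\tau/2)=\frac{(y+256)^3}{y^2}\quad\text{with}\quad y=\frac{16(1-\lambda)^2}{\lambda},
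\end{equation}
both of which are invariant under $\lambda\mapsto1/\lambda$, and Landen's transformation
\begin{equation}\label{Landen}
\frac{\lambda(\tau)^2}{1-\lambda(\tau)}=\frac{16\lambda(2\tau)}{(1-\lambda(2\tau))^2}.
\end{equation}

Let $k=2h$ be positive and even. The elements of $M_k(\Gamma(2))$ are the forms $g=\theta^{2k}G(\lambda)$, where $G$ is a polynomial of degree at most $h$. We call $G$ the polynomial of $g$. Then $\ord_\tau g=\ord_{\lambda(\tau)}G$, and $\ord_0G$ is the order of $g$ in $q$. The polynomials of $g(\tau+1)$ and $\tau^{-k}g(-1/\tau)$ are
\begin{equation}\label{involutions}
G^\sigma:=(1-\lambda)^hG\Big(\frac{\lambda}{\lambda-1}\Big)\qquad\text{and}\qquad(-1)^hG(1-\lambda).
\end{equation}
The Hecke operator at $3$ acts on $M_k(\Gamma(2))$, and hence on polynomials, by
\[
(Tg)(\tau)=3^{k-1}g(3\tau)+\frac13\sum_{b=0}^2g\Big(\frac{\tau+2b}{3}\Big).
\]
It sends $\sum c_nq^n$ to $\sum(c_{3n}+3^{k-1}c_{n/3})q^n$. An \emph{eigenpolynomial} is a nonzero $G\in\Qbar[\lambda]$ of degree at most $h$ which is an eigenvector of $T$.

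Fix a valuation $v$ on $\Qbar\subset\C$ with $v(2)=1$. Let $\OO$ be its valuation ring and $\mm$ the maximal ideal of $\OO$. We also put $R=\Z_{(2)}[\lambda]$. Zeros are counted with multiplicity.

\subsection{The Hecke operator at $3$ as a differential operator}

Everything will be deduced from the following differential equation. What matters is that the congruences depend on the weight only through the parity of $h$.

\begin{proposition}\label{ODE}
Every eigenpolynomial $G$ satisfies an equation
\begin{equation}\label{eq:ODE}
\sum_{m\ge0}L_m\,G^{(m)}=0,
\end{equation}
in which, for certain $U_m,V_m\in\OO[\lambda]$,
\begin{align*}
L_0&=2U_0, & L_3&=A\big(A'(2-3A)+4U_3\big),\\
L_1&=2U_1, & L_4&=2A^2(1-A+2U_4),\\
L_2&=A(h+2U_2), & L_m&=2^{m-3}A^2(2U_m+AV_m)\qquad(m\ge5).
\end{align*}
\end{proposition}

We first express $T$ as a trace. Let
\[
\Lambda=R[p]/(p^4+2p^3-2\lambda p-\lambda),
\]
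and let $\Tr:\Lambda\to R$ be the trace. The traces of $1,p,p^2,p^3$ are $4,-2,4,6\lambda-8$, so
\begin{equation}\label{even}
\Tr(\Lambda)\subset2R .
\end{equation}
The element $1+2p$ has norm $-3$ and is thus a unit. We may therefore define elements of $\Lambda$ by
\[
\eta=p+p^2,\qquad \eps=\frac{p(2+p)(1-p^2)(1+p+p^2)}{(1+2p)^3}.
\]

\begin{lemma}\label{TraceLemma}
For every polynomial $G$ of degree at most $h$,
\[
3\,TG=\Tr\big((1+4\eta)^h\,G(\lambda+4\eps)\big).
\]
The characteristic polynomial of $\eps$ is $x^4-e_1x^3+e_2x^2-e_3x+e_4$, where
\[
e_1=32AA',\quad e_2=24A(1-2A),\quad e_3=2AA'(2-3A),\quad e_4=-A^2(1-A).
\]
\end{lemma}

\begin{proof}
Put
\[
\alpha(p)=\frac{p(2+p)^3}{(1+2p)^3},\qquad\beta(p)=\frac{p^3(2+p)}{1+2p}.
\]
The relation defining $\Lambda$ is $\beta(p)=\lambda$, and one checks that $\alpha-\beta=4\eps$. Jacobi's cubic transformation \cite[Chapter 19, Entry 5(vi)]{Ber} states that if $1+2P(\tau)=\theta(\tau)^2/\theta(3\tau)^2$, then
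\[
\lambda(\tau)=\alpha(P(\tau)),\qquad\lambda(3\tau)=\beta(P(\tau)).
\]
Let $\tau_b=(\tau+2b)/3$ for $b=0,1,2$. Then $p=P(\tau_b)$ satisfies
\[
\beta(p)=\lambda(\tau),\qquad\alpha(p)=\lambda(\tau_b),\qquad1+2p=\theta(\tau_b)^2/\theta(\tau)^2 .
\]
The involution $p\mapsto-(2+p)/(1+2p)$ exchanges $\alpha$ and $\beta$, and takes $1+2p$ to $-3/(1+2p)$. Applying it to $P(\tau)$ gives a fourth $p$, with
\[
\beta(p)=\lambda(\tau),\qquad\alpha(p)=\lambda(3\tau),\qquad1+2p=-3\theta(3\tau)^2/\theta(\tau)^2 .
\]
The four values of $\alpha(p)$ have different $q$-expansions. So we have found all four roots of $\beta(p)=\lambda$, and the four conjugates of $\eps$ are distinct. Since $(1+2p)^k=(1+4\eta)^h$, the first assertion follows from the definition of $T$.

For the second, put $X=p(2+p)/(1+2p)$ and $Y=1-X$. Direct computation gives
\[
\alpha\beta=X^4,\qquad(1-\alpha)(1-\beta)=Y^4,\qquad(\alpha-\beta)^2=16X^2Y^2(1-XY).
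\]
As $1+X^4+Y^4=2(1-XY)^2$, we obtain the modular equation
\[
(\alpha-\beta)^4=128\,\alpha\beta(1-\alpha)(1-\beta)(2-\alpha-\beta+2\alpha\beta).
\]
With $\beta=\lambda$ and $\alpha=\lambda+4\eps$, this becomes
\[
\eps^4=A\,(A+4A'\eps-16\eps^2)(1-A-2A'\eps).
\]
Expanding, and using $A'^2=1-4A$, gives the stated quartic. It is the characteristic polynomial because the conjugates of $\eps$ are distinct.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ODE}]
By Lemma \ref{TraceLemma} and Taylor's formula,
\begin{equation}\label{Taylor}
3\,TG=\sum_{m\ge0}4^mS_m\frac{G^{(m)}}{m!},\qquad S_m=\Tr\big((1+4\eta)^h\eps^m\big)\in2R .
\end{equation}
Since $A$ divides $e_1,e_2,e_3$ and $A^2$ divides $e_4$, each conjugate of $\eps$ vanishes to order at least $1/3$ at $\lambda=0$ and at $\lambda=1$. Hence
\begin{equation}\label{Adiv}
A^{\lceil m/3\rceil}\mid S_m .
\end{equation}
The leading coefficient of $A$ is $-1$, so this divisibility holds in $R$, and we may cancel factors of $A$ in congruences modulo powers of $2$.

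Put $t_m=\Tr(\eps^m)$. The binomial theorem and \eqref{even} give
\begin{equation}\label{Scong}
S_m\equiv t_m+4h\Tr(\eta\eps^m)\pmod{32},\qquad S_m\equiv t_m\pmod 8 .
\end{equation}
By Newton's identities,
\begin{align*}
t_1&\equiv0\pmod{32}, & t_3&\equiv6AA'(2-3A)\pmod 8,\\
t_2&\equiv16A\pmod{32}, & t_4&\equiv4A^2(1-A)\pmod8,
\end{align*}
and $t_m\equiv-e_4t_{m-4}\pmod4$ for $m\ge5$. Consequently
\begin{equation}\label{mod4}
S_m\in4R\qquad\text{whenever } m\not\equiv3\pmod4 .
\end{equation}

We need $S_0,S_1,S_2$ more precisely. If $h\le2$, then $M_k(\Gamma(2))$ consists of Eisenstein series, and $T$ is the scalar $1+3^{k-1}$. Taking $G=1,\lambda,\dots,\lambda^h$ in \eqref{Taylor} shows that $S_m=0$ for $1\le m\le h\le 2$. The cases $m=h=1$ and $m=h=2$ of \eqref{Scong} now give
\[
\Tr(\eta\eps)\equiv0\pmod8,\qquad\Tr(\eta\eps^2)\equiv2A\pmod4 .
\]
These traces do not depend on $h$. So for all $h$,
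\[
S_1\equiv0\pmod{32},\qquad S_2\equiv8hA\pmod{16}.
\]
Also $\Tr\eta=2$, and $\eta^2=p^2+\lambda(1+2p)$ has trace $4$. By \eqref{even}, $S_0$ is therefore congruent modulo $128$ to the integer $c_0=4+8h+64\binom h2$.

It follows from \eqref{Taylor} that $(3T-c_0)/128$ preserves the lattice of polynomials in $R$ of degree at most $h$. If $TG=aG$ with $G\ne0$, we conclude that $3a-c_0\in128\,\OO$. Thus \eqref{eq:ODE} holds with
\[
L_0=\frac{S_0-3a}{64}\in2\OO[\lambda],\qquad L_m=\frac{4^{m-3}S_m}{m!}\quad(m\ge1).
\]
The polynomials $L_1=S_1/16$, $L_2=S_2/8$, $L_3=S_3/6$ and $L_4=S_4/6$ have the required shape by the congruences above and \eqref{Adiv}.

Finally let $m\ge5$, and let $\delta$ be the sum of the binary digits of $m$. Since $v(m!)=m-\delta$, the polynomial $2^{3-m}L_m$ is a unit times $2^{\delta-3}S_m$. The latter lies in $R$: use \eqref{mod4} if $m\not\equiv3\pmod 4$, and otherwise use $\delta\ge2$ and $S_m\in2R$. For $m=5,6$ it lies in $2A^2R$, by \eqref{Adiv}, \eqref{mod4} and $\delta=2$. For $m\ge7$ it lies in $A^3R$ by \eqref{Adiv}.
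\end{proof}

\subsection{Zeros of eigenpolynomials}

We first treat points which are not $2$-adically close to a cusp.

\begin{proposition}\label{Local}
Let $G$ be an eigenpolynomial and let $z\in\OO$.
\begin{enumerate}
\item If $v(A(z))<1$, then $\ord_zG\le2$.
\item If $v(A(z))=1$, then $\ord_zG\le3$. If moreover $\ord_zG=3$, then $G''(z')\ne0$ for every $z'\neq z$ with $v(z'-z)\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the ring of divided powers $\DD=\bigoplus_{n\ge0}\OO\, w^n/n!$, with its derivation $\partial=d/dw$. On $\DD/\mm\DD$ the operator $\partial$ is locally nilpotent, and the kernel of $\partial^r$ is spanned by the $w^n/n!$ with $n<r$. Write
\[
H(w)=G(z+2w)=\sum_nd_n\frac{w^n}{n!},
\]
and scale $G$ so that $\min_nv(d_n)=0$. Then $H\in\DD$, and its image $\overline H$ in $\DD/\mm\DD$ is nonzero. Multiplying \eqref{eq:ODE} by $8/A(z)^2$ gives
\[
\sum_mC_m\,\partial^mH=0,\qquad C_m=\frac{2^{3-m}L_m(z+2w)}{A(z)^2}.
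\]
Put $c=2/A(z)\in\OO$ and
\[
\mu=\frac{A(z+2w)}{A(z)}=1+c(1-2z)w-2cw^2\equiv1+cw\pmod 2 .
\]
For $U\in\OO[\lambda]$ we have $U(z+2w)\equiv U(z)\pmod2$. So Proposition \ref{ODE} shows that $C_m\in\OO[w]$, and that modulo $2$
\begin{gather*}
C_0\equiv C_1\equiv0,\qquad C_2\equiv hc\mu,\qquad C_3\equiv\mu(c+\mu),\\
C_4\equiv\mu^2(1-A(z)),\qquad C_m\equiv\mu^2A(z)V_m(z)\quad(m\ge5).
\end{gather*}

Suppose that $v(A(z))<1$. Then $c\in\mm$, so $\mu$ reduces to $1$, and the reduced equation has the form
\[
(1+\gamma_1\partial+\gamma_2\partial^2+\cdots)\,\partial^3\overline H=0
\]
with constants $\gamma_i$. The first factor is invertible because $\partial$ is locally nilpotent. Hence $\partial^3\overline H=0$, so one of $d_0,d_1,d_2$ is a unit. This proves (1).

Suppose that $v(A(z))=1$. In $\DD/\mm\DD$ we have $w^2=0$, so $\mu^2=1$. The reduced equation says that $W=\partial^2\overline H$ is killed by
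\[
\mu\partial^2+(c+\mu)\partial+hc=
\begin{cases}
(1+\partial)\circ\mu\circ\partial&\text{if $h$ is even},\\
\partial\circ\mu\circ(1+\partial)&\text{if $h$ is odd}.
\end{cases}
\]
Both $\mu$ and $1+\partial$ are invertible. For even $h$ we get $\partial W=0$. For odd $h$ we apply $\partial$ once more; since $\partial^2$ commutes with $\mu$ in characteristic $2$, we get $\partial^2W=0$. In either case $\partial^4\overline H=0$. So $d_n\in\mm$ for all $n\ge4$, and $\ord_zG\le3$.

If $\ord_zG=3$, then $d_0=d_1=d_2=0$ and $d_3$ is a unit. For $w\ne0$ with $v(w)\ge1$ we have $w^{n-1}/n!\in\OO$ for all $n\ge1$, whence
\[
\frac{H''(w)}{w}=\sum_{n\ge1}d_{n+2}\frac{w^{n-1}}{n!}\equiv d_3\not\equiv0\pmod\mm .
\]
This proves (2).
\end{proof}

Near $\lambda=0$ we can control the eigenforms whose expansions involve only odd powers of $q$.

\begin{proposition}\label{Odd}
An eigenpolynomial $F$ with $F^\sigma=-F$ has at most two zeros in the disc $v(\lambda)\ge1$.
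\end{proposition}

\begin{proof}
Put $s=\lambda^2/(1-\lambda)$, which is invariant under $\lambda\mapsto\lambda/(\lambda-1)$, and put
\[
\Phi=\begin{cases}\lambda(1-\lambda)^{(h-1)/2}&\text{if $h$ is odd},\\ \lambda(1-\lambda/2)(1-\lambda)^{h/2-1}&\text{if $h$ is even},\end{cases}
\qquad B_l=\frac{\Phi\,s^l}{(2l+1)!}\quad(1\le2l+1\le h).
\]
Each $B_l$ is a polynomial of degree at most $h$ with $B_l^\sigma=-B_l$, and its lowest term is $\lambda^{2l+1}/(2l+1)!$. A nonzero polynomial on which $\sigma$ acts by $-1$ has odd order at $0$. By successive subtraction, we can therefore write $F=\sum b_lB_l$. Scale $F$ so that $\min_lv(b_l)=0$, and let $r$ be the least index for which $b_r$ is a unit. We claim that $r=0$.

Suppose that $r\ge1$, and put $d_n=F^{(n)}(0)$. The coefficients of $\Phi s^l$ lie in $\frac12\Z$, and in $\Z$ if $h$ is odd. For $n>2l+1$ the integer $n!/(2l+1)!$ is even, so $B_l^{(n)}(0)$ is an integer, and is even if $h$ is odd. Thus all $d_n$ lie in $\OO$, and
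\begin{equation}\label{dn}
d_0,\dots,d_{2r}\in\mm,\qquad hd_{2r}\in2\mm,\qquad d_{2r+1}\in\OO^\times .
\end{equation}
Write $L_m=\sum_i\ell_{m,i}\lambda^i$. Differentiating \eqref{eq:ODE} exactly $n=2r-1$ times at $\lambda=0$ gives
\[
\sum_{m\ge0}\ \sum_{i=0}^{n}\ell_{m,i}\;n(n-1)\cdots(n-i+1)\;d_{n+m-i}=0 .
\]
The product $n(n-1)\cdots(n-i+1)$ is even when $i\ge2$. By Proposition \ref{ODE} and \eqref{dn}, the following terms lie in $2\mm$.
\begin{itemize}
\item Those with $m\le1$, since $\ell_{m,i}\in2\OO$ and $n+m-i\le2r$.
\item Those with $m\in\{2,3\}$ and $i\neq1$, since $\ell_{m,0}=0$, while $n+m-i\le2r$ for $i\ge2$.
\item The term $(m,i)=(2,1)$, since $\ell_{2,1}\equiv h\pmod2$.
\item Those with $m\ge4$, since $L_4\in2\lambda^2\OO[\lambda]$ and $L_m\in4\OO[\lambda]$ for $m\ge5$.
\end{itemize}
The only remaining term is $\ell_{3,1}\,n\,d_{2r+1}$. It has valuation exactly $1$, because $\ell_{3,1}\equiv2\pmod4$ and $n$ is odd. This contradiction proves the claim.

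If $v(\lambda)\ge1$, then $v(s)\ge2$, while $v((2l+1)!)<2l$ for $l\ge1$. So $\sum_lb_ls^l/(2l+1)!\equiv b_0\pmod\mm$ is a unit. The zeros of $F$ in the disc are therefore those of $\Phi$: a simple zero at $0$ and, for even $h$, a simple zero at $2$.
\end{proof}

\section{Application to Eigenforms of Level One}

Let $f=\sum_{n\ge1}a_ne^{2\pi in\tau}$ be a cuspidal Hecke eigenform of weight $k$ for $\SL_2(\Z)$. We normalize it by $a_1=1$, so that all $a_n$ are algebraic. The forms
\[
f(\tau/2),\qquad f(\tau),\qquad2^kf(2\tau)
\]
lie in $M_k(\Gamma(2))$. Let $P_1,P_2,P_3$ be their polynomials. The formula for $T$ on $q$-expansions shows that $P_1,P_1^\sigma,P_2,P_3$ are eigenpolynomials with eigenvalue $a_3$. Both $P_2$ and $P_3$ are fixed by $\sigma$. The modularity of $f$ and the equation $T_2f=a_2f$ give
\begin{equation}\label{T2}
P_3(\lambda)=(-1)^hP_1(1-\lambda),\qquad P_1+P_1^\sigma+P_3=2a_2P_2 .
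\end{equation}
We begin by transferring Proposition \ref{Odd} to $P_1$.

\begin{lemma}\label{Cusp}
The polynomial $P_1$ has at most two zeros in the disc $v(\lambda)\ge1$.
\end{lemma}

\begin{proof}
Let $n$ be the number of zeros of $P_1$ with $v(\lambda)>0$. We may assume that $n\ge2$.

We claim that each of $P_2,P_3$ has at least $2n$ zeros with $v(\lambda)\ge1$. Let $t\in\{1,2\}$, and let $x\ne0$ be a zero of $P_t$ with $v(x)>0$. The equation
\[
\frac{z^2}{1-z}=\frac{16x}{(1-x)^2}
\]
has two distinct solutions, both with $v(z)=2+v(x)/2$. Different choices of $x$ give different solutions. If $\lambda(\tau)=z$, then $\lambda(2\tau)\in\{x,1/x\}$ by \eqref{Landen}. The order of $f$ at a point depends only on the value of $j$ there, so \eqref{jformulas} shows that $\ord_{1/x}P_t=\ord_xP_t$. Hence $\ord_zP_{t+1}=\ord_xP_t$. Since also $\ord_0P_{t+1}=2\ord_0P_t$, the claim follows.

Put $|x|=2^{-v(x)}$. For $G=\sum c_m\lambda^m=c\prod(\lambda-z_l)$, consider the Gauss norm
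\[
\|G\|_r=\max_m|c_m|r^m=|c|\prod_l\max(r,|z_l|).
\]
The number of zeros of $G$ in $|\lambda|\le r$ is the largest $m$ at which the first maximum is attained. Our counts of zeros give
\[
\|P_1\|_{1/2}\ge2^{-n}\|P_1\|_1,\qquad\|P_t\|_{1/2}\le2^{-2n}\|P_t\|_1\quad(t=2,3).
\]
The two involutions in \eqref{involutions} preserve integrality of coefficients, so they preserve $\|\cdot\|_1$. By \eqref{T2}, both $\|P_3\|_1$ and $\|2a_2P_2\|_1$ are then at most $\|P_1\|_1$. Setting $F=(P_1-P_1^\sigma)/2$, we find
\[
\|P_1-F\|_{1/2}=\big\|\tfrac12(2a_2P_2-P_3)\big\|_{1/2}\le2^{1-2n}\|P_1\|_1<\|P_1\|_{1/2}.
\]
So $P_1$ and $F$ have the same number of zeros in $|\lambda|\le1/2$. As $F$ is an eigenpolynomial with $F^\sigma=-F$, Proposition \ref{Odd} finishes the proof.
\end{proof}

\begin{theorem}\label{Main}
We have $\ord_\tau f\le2$ for every $\tau\in\HH$, and $\ord_if\le1$.
\end{theorem}

\begin{proof}
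Let $\tau$ be a zero of $f$, let $\nu=\ord_\tau f$, and let $J=j(\tau)$. The number $J$ is algebraic, since $\lambda(\tau)$ is a root of $P_2$. The form $f$ has order $\nu$ at every point of $\HH$ where $j=J$. We distinguish three cases.

\emph{Case 1: $J=1728$.} The point $\tau_1=(i-1)/2$ has $\lambda(\tau_1)=2$, and both $\tau_1$ and $2\tau_1$ are equivalent to $i$. So $P_2$ and $P_3$ both have order $\nu$ at $\lambda=2$. They are linearly independent, so some nonzero linear combination $G$ has order greater than $\nu$ there. The map $\lambda\mapsto\lambda/(\lambda-1)$ fixes $2$ and has derivative $-1$ at that point. Hence every nonzero polynomial fixed by $\sigma$ has order congruent to $h$ modulo $2$ at $\lambda=2$. It follows that $\ord_2G\ge\nu+2$. But $G$ is an eigenpolynomial and $v(A(2))=1$, so Proposition \ref{Local}(2) gives $\nu\le1$.

\emph{Case 2: $v(J)\ge6$ and $J\ne1728$.} This includes $J=0$. Choose a value $z$ of $\lambda$ at which $j=J$, so that $\ord_zP_2=\nu$. Using the symmetries $z\mapsto1/z$ and $z\mapsto1-z$, we may arrange that $v(z)\ge0$ and $v(1-z)=0$. If $v(z)>0$, then $v(J)=8-2v(z)$ by \eqref{jformulas}. Thus $v(A(z))=v(z)\le1$.

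If $v(z)<1$, then $\nu\le2$ by Proposition \ref{Local}(1). If $v(z)=1$, put $z'=z/(z-1)$. Since $P_2^\sigma=P_2$, we also have $\ord_{z'}P_2=\nu$. The difference
\[
z'-z=\frac{z(2-z)}{z-1}
\]
has valuation at least $2$, and it is nonzero because $J\neq1728$. So $\nu\ge3$ would contradict Proposition \ref{Local}(2).

\emph{Case 3: $v(J)<6$.} The Newton polygon of
\[
(y+256)^3-Jy^2=y^3+(768-J)y^2+3\cdot2^{16}y+2^{24}
\]
shows that this cubic has a root $y$ with $v(y)=v(J)$. The two solutions of $16(1-z)^2=yz$ are reciprocal, so one of them has $v(z)\ge0$. This $z$ is neither $0$ nor $1$, and $\ord_zP_1=\nu$ by \eqref{jformulas}. Moreover
\[
2v(1-z)-v(z)=v(J)-4<2 .
\]
At most one of $v(z)$ and $v(1-z)$ is positive. So if $v(z)<1$, then $v(A(z))<1$, and Proposition \ref{Local}(1) gives $\nu\le2$. If $v(z)\ge1$, then Lemma \ref{Cusp} gives $\nu\le1$, because $P_1$ also vanishes at $0$.
\end{proof}

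The last sentence of Theorem \ref{MainIntro} now follows from the congruences $\ord_if\equiv k/2\pmod2$ and $\ord_\rho f\equiv k\pmod3$.

\begin{proof}[Proof of Corollary \ref{Faber}]
Away from the orbits of $i$ and $\rho$, the function $j$ is a local coordinate, so $\Psi$ has no root of multiplicity greater than $2$ outside $\{0,1728\}$. A root at $0$ would give $\ord_\rho f\ge3$, and a root at $1728$ would give $\ord_if\ge2$. Theorem \ref{Main} excludes both.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Critical}]
Suppose that $f'(\tau)=f''(\tau)=0$. Then $f(\tau)\ne0$ by Theorem \ref{Main}. Put $D=(2\pi i)^{-1}d/d\tau$. The functions
\[
kfD^2f-(k+1)(Df)^2\qquad\text{and}\qquad Df-\frac k{12}E_2f
\]
are modular forms of level one with algebraic Fourier coefficients, so they lie in $\Qbar[E_4,E_6]$. The first is nonzero, as its expansion begins with $-e^{4\pi i\tau}$, and it vanishes at $\tau$. Hence $E_4(\tau)$ and $E_6(\tau)$ are algebraically dependent. Evaluating the second at $\tau$, and using $f(\tau)\neq0$, shows that $E_2(\tau)\in\Qbar(E_4(\tau),E_6(\tau))$. This contradicts the theorem of Chudnovsky \cite{Chu} that, for every $\tau\in\HH$, at least two of $E_2(\tau),E_4(\tau),E_6(\tau)$ are algebraically independent.
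\end{proof}

\end{document}
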